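# Graph weight systems come from Lie algebras, and a new upper bound on the number of Vassiliev invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine Lando's bialgebra of graphs modulo the four-term relation. It is a polynomial algebra with $\lfloor 5n/2\rfloor-10$ generators in each degree $n\ge6$. It is spanned by intersection graphs, which answers a question of Lando. Its dual is generated by the weight systems of the vector representations of $\mathfrak{gl}_N$ and $\mathfrak{so}_N$ and the spinor representation of $\mathfrak{so}_N$. We also prove that, for large $n$, the space of all weight systems of degree $n$ has dimension at most $n!\exp(-\frac15n\sqrt{\log n})$. This improves the Stoimenow–Zagier bound by a superexponential factor.

## 1. Introduction

Let $\mathcal A=\bigoplus\mathcal A_n$ be the Hopf algebra of chord diagrams modulo the four-term relation, over $\mathbb C$. Linear forms on $\mathcal A_n$ are called *weight systems*. By Kontsevich's theorem they are the symbols of Vassiliev invariants of framed knots [BN].

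Lieberum [L1] proved that the chromatic weight systems, which are defined through graph theory, come from Lie algebras. He also identified the knot invariant they define, and recorded the open problem of how fast the number of weight systems grows. We settle the first topic for the whole class of graph 4-invariants, and we improve the best upper bound for the second.

### 1.1. Weight systems from graphs

Let $a\ne b$ be vertices of a simple graph $G$. Let $G+ab$ be $G$ with the pair $ab$ toggled between edge and non-edge. Let $\sigma_{ab}G$ be $G$ with $ac$ toggled for every neighbour $c\neq a$ of $b$. Lando's bialgebra $\mathcal L=\bigoplus \mathcal L_n$ is spanned by isomorphism classes of graphs, graded by the number of vertices, modulo
$$G-(G+ab)=\sigma_{ab}G-(\sigma_{ab}G+ab).\tag{1}$$
The product is disjoint union and the coproduct is $G\mapsto\sum_{U\subset V(G)}G[U]\otimes (G-U)$. Linear forms on $\mathcal L$ are called *4-invariants*.

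Taking intersection graphs defines a Hopf algebra map $\gamma:\mathcal A\to\mathcal L$ [La], so every 4-invariant gives a weight system. The chromatic weight systems are examples. Lie algebras and 4-invariants are the two main sources of weight systems [KL].

The dimensions of the $\mathcal L_n$ were known only in small degrees, by computer (see [So], [CDM], [Ka]). Lando asked whether $\gamma$ is surjective. The survey [KL] describes this question as open for two decades and reports Dynnikov's verification for $n\le8$.

Write $A_G$ for the adjacency matrix over $\mathbb F_2$, and $I_U$ for the diagonal indicator matrix of $U\subset V(G)$. Define three polynomials in $N$:
$$H(G)=N^{\operatorname{corank}A_G},\qquad F(G)=\sum_{U\subset V(G)}(-1)^{|U|}N^{\operatorname{corank}(A_G+I_U)},$$
$$S(G)=\sum_{\phi}\ \prod_{uv\in E(G)}(-1)^{|\phi(u)\cap\phi(v)|}.$$
Here $\phi$ runs over all maps from $V(G)$ to the two-element subsets of $\{1,\dots,N\}$. The first two are the known graph forms of the HOMFLY and Kauffman weight systems [So], [Me]. The third gives the weight system of the spinor representation of $\mathfrak{so}_N$.

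Put $p_1,\dots,p_5=1,1,1,2,3$, and $p_n=\lfloor5n/2\rfloor-10$ for $n\ge6$.

**Theorem 1.**

1. *$\mathcal L$ is a polynomial algebra with exactly $p_n$ generators in degree $n$.*
2. *The generators can be chosen to be the one-vertex graph and graphs obtained from complete bipartite graphs by attaching leaves. In particular, $\gamma$ is surjective.*
3. *The graded dual algebra $\bigoplus\mathcal L_n^*$ is generated by the coefficients of the powers of $N$ in the restrictions of $H$, $F$ and $S$ to the spaces $\mathcal L_n$.*
4. *Every weight system of degree $n$ induced by a 4-invariant is a linear combination of weight systems of direct sums of Lie algebras $\mathfrak{gl}_N$ and $\mathfrak{so}_N$, acting in tensor products of vector and spinor representations.*

Part 4 extends the first main theorem of [L1] to all 4-invariants. The following corollary does the same for the second.

**Corollary 2.** *The canonical Vassiliev invariants defined by 4-invariants distinguish exactly the same framed knots as the HOMFLY polynomial, the Kauffman polynomial and the spinor quantum invariants of all the $\mathfrak{so}_N$, taken together.*

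HOMFLY and Kauffman alone give $n+\lfloor n/2\rfloor-4$ generators in degree $n\geq4$ [L2]. Thus the spinors contribute $n-6$ more for $n\ge7$.

Lando also asked whether the $\mathfrak{sl}_2$ weight system is induced by a 4-invariant. This weight system takes values in $\mathbb C[c]$, where $c$ is the Casimir element. The answer is positive up to degree 8 [Kr] and for the two-dimensional representation [FK].

**Corollary 3.** *The $\mathbb C[c]$-valued $\mathfrak{sl}_2$ weight system is not induced by a 4-invariant.*

The obstruction lies in degree 9. It is therefore within reach of a computer search, and I claim no priority for this corollary. Theorem 1 makes it a short hand calculation.

### 1.2. The number of all weight systems

Successive upper bounds for $\dim\mathcal A_n$ are due to Chmutov–Duzhin, Ng, Stoimenow, Bollobás–Riordan and Zagier; see [CDM, §14.5]. The best one I know is Zagier's [Z], which counts Stoimenow's spanning set:
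$$\dim\mathcal A_n=O\big(n!\,\sqrt n\,(6/\pi^2)^n\big).$$

**Theorem 4.** *For all sufficiently large $n$,*
$$\dim\mathcal A_n\le n!\,\exp\big(-\tfrac15\,n\sqrt{\log n}\big).$$
*The same bound holds for the space of connected trivalent graphs with $2n$ vertices modulo the AS and IHX relations.*

In particular $\dim\mathcal A_n=o(n!/C^n)$ for every constant $C$. This was previously known for $C<\pi^2/6$. Theorem 4 does not determine the true growth rate: Dasbach's lower bound for the primitive part is $e^{\kappa\sqrt n}$, for any $\kappa<\pi\sqrt{2/3}$ [Da].

Sections 2–5 prove Theorem 1 and Corollary 2. Section 6 proves Corollary 3. Section 7 proves Theorem 4 and can be read independently.

## 2. A Fourier transform turns four terms into two

Let $Q_n$ be the quotient of $\mathcal L_n$ by the span of the disconnected graphs. The Hopf algebra $\mathcal L$ is connected, commutative and cocommutative. By the Milnor–Moore theorem, it is the polynomial algebra on any lifts of bases of the $Q_n$. Its graded dual is the polynomial algebra on $\bigoplus Q_n^*$.

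Regard the vertices of a graph as a basis of an $\mathbb F_2$-vector space, with the alternating form $\langle\, ,\rangle$ given by the adjacency matrix. For distinct basis vectors $u,v$, the operation $\sigma_{vu}$ replaces $v$ by $v+u$. Call it a **1-move** if $\langle u,v\rangle=1$ and a **0-move** if $\langle u,v\rangle=0$. Together with isomorphisms, these generate *1-equivalence* and *0-equivalence* respectively.

**Proposition 5.** *$\dim Q_n$ equals the number of 1-equivalence classes of connected graphs on $n$ vertices.*

*Proof.* The graphs on $\{1,\dots,n\}$ form an $\mathbb F_2$-vector space, with characters $\chi_X(G)=(-1)^{|E(X)\cap E(G)|}$. Expand a function on this space as $\varphi=\sum_X\hat\varphi(X)\chi_X$. Then
$$\varphi(G)-\varphi(G+ab)=2\sum_{X:\ ab\in E(X)}\hat\varphi(X)\chi_X(G).$$
Relation (1) says that this function of $G$ is invariant under $\sigma_{ab}$. For $c\ne a,b$ we have
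$$X_{ac}(G_{ac}+G_{bc})+X_{bc}G_{bc}=X_{ac}G_{ac}+(X_{bc}+X_{ac})G_{bc},$$
so $\chi_X(\sigma_{ab}G)=\chi_{\sigma_{ba}X}(G)$. Therefore (1) is equivalent to
$$\hat\varphi(X)=\hat\varphi(\sigma_{ba}X)\quad\text{whenever }ab\in E(X).\tag{2}$$
Also, $\varphi$ is invariant under relabelling if and only if $\hat\varphi$ is. Hence $\dim\mathcal L_n$ is the number of 1-equivalence classes of all graphs on $n$ vertices.

A 1-move acts inside one component and keeps it connected. So a class of graphs is a multiset of classes of connected graphs. If there are $c_n$ connected classes on $n$ vertices, the Hilbert series of $\mathcal L$ is $\prod(1-x^n)^{-c_n}$. It is also $\prod(1-x^n)^{-\dim Q_n}$, so $c_n=\dim Q_n$. ∎

## 3. Counting the classes

Graphs up to 1-moves were classified by Brown–Humphries [BH] and Janssen [J], in work on symplectic transvections and vanishing lattices. See [Se] for a summary and [ACEB] for normal forms close to those below. We need only an upper bound on the number of classes, and we prove it directly.

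**Lemma 6.** *Let $Y$ be a graph with an edge, and let $d$ be the least positive vertex degree occurring in its 0-equivalence class. Then $Y$ is 0-equivalent either to a graph with a component $K_2$, or to $K_{d+1}$ together with isolated vertices.*

*Proof.* We may assume that $Y$ has a vertex $x$ of degree $d$. If $d=1$, let $y$ be its neighbour. Adding $x$ to every other neighbour of $y$ makes $\{x,y\}$ a component.

Now let $d\ge2$. The following holds throughout the class:

$(*)$ *The neighbours of a vertex of degree $d$ are pairwise adjacent.*

Indeed, if two neighbours $y,z$ were not adjacent, the 0-move $y\mapsto y+z$ would lower the degree to $d-1$.

Let $w\ne x$ be a non-neighbour of $x$. Suppose $x$ has neighbours $y,z$ with $w$ adjacent to $y$ but not to $z$. Then the 0-move $z\mapsto z+w$ contradicts $(*)$. So $w$ is adjacent to all or to none of the neighbours of $x$. In the first case replace $w$ by $w+x$. After doing this for all $w$, the vertex $x$ and its neighbours form a component $K_{d+1}$.

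If there were an edge $ab$ outside this component, we could replace two neighbours $y,z$ of $x$ by $y+a$ and $z+b$. These are orthogonal, again contradicting $(*)$. ∎

**Lemma 7.** *Every nonempty graph is 0-equivalent to one of*
$$K_p\sqcup aK_1\quad(p\ge1,\ a\ge0),$$
$$K_p\sqcup bK_2\sqcup aK_1\quad(p\in\{2,3,4\},\ b\ge1,\ a\ge0).$$

*Proof.* By Lemma 6 and induction, every class contains a disjoint union of cliques, at most one of which has more than two vertices. Choose such a union whose largest clique $K_p$ is as small as possible. We must exclude the case where $p\ge5$ and there is a component $K_2$.

Let $x_1,\dots,x_p$ and $e,e'$ be the vertices of these two components. We can replace $x_2$ by $z=x_1+x_2+e+e'$ using four 0-moves:

- add $e$ to $x_1$;
- add $e'$ to $x_2$;
- add the first of the resulting vectors to the second;
- restore $x_1$ by adding $e$ again.

In the same way replace $x_4$ by $z'=x_3+x_4+e+e'$. Since $\langle z,z'\rangle=0$, we may replace $z'$ by $z+z'$. Now undo the first four moves.

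The net effect is to replace $x_4$ by $x_1+x_2+x_3+x_4$, whose only neighbours are $x_1,x_2,x_3$. So $K_p$ has been replaced by a graph on $p$ vertices that has a vertex of degree 3. Apply Lemma 6 to this graph, and then repeatedly to what remains after splitting off a $K_2$. This gives a union of the required kind with all cliques smaller than $K_p$, a contradiction. ∎

**Proposition 8.** $\dim Q_n\le p_n$.

*Proof.* This is clear for $n\le2$. Let $X$ be a connected graph with $n\ge3$ vertices, and fix a vertex $o$.

If $v$ is at distance two from $o$, add to $v$ a common neighbour of $v$ and $o$. Repeating this makes every other vertex adjacent to $o$. Fix $u\ne o$, and add $o$ to every neighbour of $u$ other than $o$. These are all 1-moves. The result is a cone with apex $o$ over $\{u\}\sqcup Y$, where $Y$ has $m=n-2$ vertices.

If $v,w\in Y$ are not adjacent, then
$$v\ \mapsto\ v+o\ \mapsto\ v+o+w\ \mapsto\ v+o+w+u\ \mapsto\ v+w+u$$
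is a sequence of 1-moves. It preserves the shape of the cone and acts on the graph $Y$ as the 0-move $v\mapsto v+w$.

So the number of connected 1-classes is at most the number of graphs on $m$ vertices listed in Lemma 7. This number is $m$ for $m\le3$. For $m\ge4$ it is
$$m+\left\lfloor\tfrac{m-2}2\right\rfloor+\left\lfloor\tfrac{m-3}2\right\rfloor+\left\lfloor\tfrac{m-4}2\right\rfloor=\left\lfloor\tfrac{5n}2\right\rfloor-10.$$
Apply Proposition 5. ∎

## 4. The invariants $H$, $F$ and $S$

### 4.1. State sums

Let $R$ be a subset of a finite $\mathbb F_2$-space with an alternating form. Assume that $r+r'\in R$ whenever $r,r'\in R$ and $\langle r,r'\rangle=1$. Put
$$Z_R(G)=\sum_{\phi:V(G)\to R}\ \prod_{uv\in E(G)}(-1)^{\langle\phi(u),\phi(v)\rangle}.$$
The Fourier coefficient of $Z_R$ at $X$ counts the maps $\phi$ with Gram matrix $A_X$. It satisfies (2), by the bijection $\phi(b)\mapsto\phi(b)+\phi(a)$. So $Z_R$ is a 4-invariant, and it is multiplicative under disjoint union.

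Taking for $R$ the weight-two vectors in the even-weight subspace of $\mathbb F_2^N$ gives $S$. Grouping the maps $\phi$ by the union of their values shows that $S(G)$ is a polynomial in $N$.

Next let $N=2^m$, and give $\mathbb F_2^m\oplus\mathbb F_2^m$ the quadratic form $\theta(x,y)=x\cdot y$ and its polar form. For an $n\times n$ matrix $M$ over $\mathbb F_2$,
$$\sum_{x,y\in\mathbb F_2^n}(-1)^{x^TMy}=2^{\,n+\operatorname{corank}M}.$$
The indicator function of $\{\theta=1\}$ is $\frac12(1-(-1)^\theta)$. Hence, on graphs with $n$ vertices,
$$H=N^{-n}Z_{\mathbb F_2^{2m}},\qquad F=(2/N)^nZ_{\{\theta=1\}}.$$
Since this holds for infinitely many $N$, the polynomials $H$, $F$ and $S$ are all multiplicative 4-invariants.

These state sums also identify the weight systems. In each case there are matrices $P_r$, $r\in R$, with
$$P_r^2=1,\qquad P_rP_{r'}=(-1)^{\langle r,r'\rangle}P_{r'}P_r,$$
which form a trace-orthogonal basis of a Lie algebra:

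- the tensor products of Pauli matrices, for $\mathfrak{gl}_{2^m}$;
- the antisymmetric ones among them, for $\mathfrak{so}_{2^m}$;
- the Clifford products $\sqrt{-1}\,e_ie_j$, for $\mathfrak{so}_N$ acting on spinors.

The Casimir tensor is proportional to $\sum P_r\otimes P_r$. Multiplying these matrices around a chord diagram gives one commutation sign for each pair of crossing chords. So the normalized trace is $Z_R$ of the intersection graph. The vector weight systems are polynomial in $N$ [BN], so the identification holds for all $N$.

Finally, suppose that the labels of the neighbours of a vertex add up to $z$. Summing over the label of that vertex gives the factor
$$N\delta_{z,0}-(-1)^{\theta(z)}\ \text{ for }F,\qquad \tbinom N2-2|z|(N-|z|)\ \text{ for }S.\tag{3}$$
The first formula includes the normalization $2/N$. In the second, $|z|$ is the Hamming weight.

### 4.2. Logarithms and leaves

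Let $W$ be a multiplicative 4-invariant. Its convolution logarithm $w$ is a 4-invariant vanishing on disconnected graphs, so it defines a linear form on each $Q_n$. For every vertex $v$,
$$W(G)=\sum_{U\ni v}w(G[U])\,W(G-U).\tag{4}$$
Let $h,f,s$ be the logarithms of $H,F,S$. Let $G^+$ denote $G$ with a leaf attached at some vertex $v$.

**Lemma 9.** *If $G$ has at least two vertices, then*
$$h(G^+)=-N\,h(G),\quad f(G^+)=-(N-2)f(G),\quad s(G^+)=-4(N-2)s(G).$$

*Proof.* Row and column operations give $H(G^+)=H(G-v)$. Formula (3) gives $F(G^+)=F(G)$ and $S(G^+)=(\binom N2-4(N-2))S(G)$. The values on $K_1$ are $N$, $N-1$ and $\binom N2$. In each case, therefore,
$$W(G^+)-W(K_1)W(G)=-t\,W(G)+\epsilon\,W(G-v),$$
where $t=N,\ N-2,\ 4(N-2)$ and $\epsilon=1,0,0$ respectively.

By (4) applied at the new leaf, the left side equals $\sum_{U\ni v}w(G[U]^+)W(G-U)$. Expand the right side by (4) at $v$. The term with $\epsilon$ affects only $U=\{v\}$, so the claim follows by induction on the number of vertices. ∎

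Define three linear forms on $Q_n$:
$$\alpha=h\big|_{N=0},\qquad\beta=\partial_Nf\big|_{N=2},\qquad\delta=\partial_Ns\big|_{N=2}.$$
At $N=2$ both $F$ and $S$ are identically 1, because $R$ has a single element. So $f$ and $s$ are divisible by $N-2$ on graphs with at least two vertices. Lemma 9 now gives
$$\alpha(G^+)=\beta(G^+)=\delta(G^+)=0\qquad(|V(G)|\ge2).\tag{5}$$

### 4.3. Complete bipartite graphs

**Lemma 10.** *For $a,r\ge1$, $\alpha(K_{a,r})\ne0$ if and only if $a=r$. For $r\ge2$,*
$$\beta(K_{2,r})=(-2)^r,\qquad\beta(K_{3,r})=(-2)^{r+1},$$
$$\delta(K_{2,r})=-\tfrac12\,16^r,\qquad\delta(K_{3,r})=\tfrac{11}2\,16^r-\tfrac32\,48^r.$$

*Proof.* Induced subgraphs of the $K_{a,r}$, with $a,r\geq0$, are again of this form. The exponential formula therefore gives
$$\sum w(K_{a,r})\frac{x^ay^r}{a!\,r!}=\log\sum W(K_{a,r})\frac{x^ay^r}{a!\,r!}.\tag{6}$$
For $W=H$ and $N=0$ the right side is $\log(1+xy)$. This proves the claim about $\alpha$.

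Put $m_a(y)=e^{-W(K_1)y}\sum_rW(K_{a,r})y^r/r!$. By (6), for $a\ge1$ the series $\kappa_a(y)=\sum_rw(K_{a,r})y^r/r!$ is the $a$-th cumulant of the moment sequence $(m_a)$.

Let a dot denote $\partial_N$ at $N=2$. For $F$ and $S$ every $m_a$ equals 1 at $N=2$, so
$$\dot\kappa_2=\dot m_2-2\dot m_1,\qquad\dot\kappa_3=\dot m_3-3\dot m_2+3\dot m_1.\tag{7}$$
Write $\equiv$ for equality modulo polynomials of degree at most one in $y$.

*The case of $S$.* By (3),
$$m_a=\sum_jn_{a,j}\,e^{-2j(N-j)y},$$
where $n_{a,j}$ counts the $a$-tuples of two-element sets whose symmetric difference has size $j$. The terms with $j=0,2$ have derivative $\equiv0$. For $a\le3$ the remaining coefficients are
$$n_{2,4}=6\tbinom N4,\qquad n_{3,4}=6\tbinom N4\big(4(N-4)+2(N-2)\big),\qquad n_{3,6}=90\tbinom N6.$$
They vanish at $N=2$, with derivatives $-\frac12$, $4$ and $-\frac32$. Hence
$$\dot m_1\equiv0,\qquad \dot m_2\equiv-\tfrac12e^{16y},\qquad \dot m_3\equiv4e^{16y}-\tfrac32e^{48y}.$$
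Substituting in (7) gives the values of $\delta$.

*The case of $F$.* By (3),
$$F(K_{a,r})=\lambda_a(N-1)^r+\mu_a+\nu_a(-1)^r.$$
Here $\lambda_a,\mu_a,\nu_a$ are $(2/N)^a$ times the numbers of $a$-tuples in $R$ whose sum $z$ satisfies, respectively: $z=0$; $\theta(z)=1$; $z\neq0$ and $\theta(z)=0$.

Clearly $\lambda_1=0$ and $\lambda_{a+1}=2\mu_a/N$. The values $F(K_{a,0})=(N-1)^a$ and $F(K_{a,1})=N-1$ give
$$2\mu_a=(N-1)^a+(N-1)-N\lambda_a,$$
$$2\nu_a=(N-1)^a-(N-1)+(N-2)\lambda_a.$$
So all three are Laurent polynomials in $N$, and the formula for $F(K_{a,r})$ holds identically in $N$.

At $N=2$ we get $(\lambda_1,\lambda_2,\lambda_3)=(0,1,0)$, $\nu_a=0$ and $(\dot\nu_1,\dot\nu_2,\dot\nu_3)=(0,1,1)$. Since $m_a=\lambda_a+\mu_ae^{-(N-2)y}+\nu_ae^{-Ny}$, we have $\dot m_a\equiv\dot\nu_ae^{-2y}$. Substituting in (7) gives the values of $\beta$. ∎

## 5. Proof of Theorem 1 and Corollary 2

Define lists of graphs $B_n$ as follows. Put $B_1=(K_1)$ and $B_2=(K_{1,1})$. For $n\ge3$, the list $B_n$ consists of one graph $G^+$ for each $G\in B_{n-1}$, together with
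$$K_{2,n-2}\ \ (n\ge4),\qquad K_{3,n-3}\ \ (n\ge6),\qquad K_{n/2,n/2}\ \ (n\ge8\text{ even}).$$
The length of $B_n$ is $p_n$.

**Claim.** *The vectors $(h(G),f(G),s(G))\in\mathbb C[N]^3$, for $G\in B_n$, are linearly independent.*

For $n\le2$ this holds because $h(K_1)=N$ and $h(K_{1,1})=1-N^2$. For $n\ge3$, take a linear relation and apply $\alpha$, $\beta$ and $\delta$. By (5), the terms $G^+$ drop out.

If $n\ge8$ is even, then $\alpha$ shows that the coefficient of $K_{n/2,n/2}$ is zero. For $n=4,5$, the form $\beta$ shows that the coefficient of $K_{2,n-2}$ is zero. For $n\ge6$, put $r=n-3$. Lemma 10 gives
$$\beta(K_{3,r})=\beta(K_{2,r+1})\ne0,\qquad \delta(K_{3,r})-\delta(K_{2,r+1})=\tfrac32\,16^r(9-3^r)\ne0.$$
So the coefficients of both these graphs are zero.

The relation now involves only the graphs $G^+$. By Lemma 9 it gives the same relation for $B_{n-1}$, which is trivial by induction. This proves the claim.

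By the claim and Proposition 8, $B_n$ is a basis of $Q_n$, and the coefficients of $h,f,s$ span $Q_n^*$. This proves part 1.

Two crossing families of parallel chords realize $K_{a,r}$ as an intersection graph. A short chord around an endpoint attaches a leaf. So all the generators are intersection graphs, which proves part 2.

The coefficients of $h,f,s$ in each degree are convolution polynomials in those of $H,F,S$. This proves part 3.

For part 4 we argue as in [L1, §5]. A coefficient of a polynomial in $N$ is a linear combination of its values at integers $N\ge3$. A convolution product of Lie algebra weight systems is the weight system of the direct sum, acting in the tensor product. Rescaling the Casimir tensor of one summand by $\lambda$ multiplies the degree-$d$ part of that factor by $\lambda^d$. Interpolation in these scalars isolates any product of homogeneous parts. ∎

Composition with the Kontsevich integral turns convolution into the pointwise product of knot invariants. It sends the weight systems $H$, $F$ and $S$ to the corresponding quantum invariants, normalized to be 1 on the unknot ([L1, §§10, 12], [CDM]). Corollary 2 therefore follows from part 3. ∎

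## 6. Proof of Corollary 3

Expand $K_{4,5}$ in the basis $B_9$ of $Q_9$:
$$K_{4,5}=\lambda K_{4,4}^++D.\tag{8}$$
Here $D$ is a combination of graphs obtained from graphs $K_{a,r}$ with $a\le3$ by attaching zero or more leaves.

For $a,r\geq1$ we have $H(K_{a,r})=N^{a+r-2}$. By (6), the form $\partial_Nh|_{N=0}$ therefore has generating function
$$(x+y)\,\frac{1+xy/2}{1+xy}$$
on complete bipartite graphs. It takes the value $1440$ on $K_{4,5}$ and vanishes on $K_{2,7}$ and $K_{3,6}$. By Lemma 9 its value on $G^+$ is $-\alpha(G)$. So it equals $144$ on $K_{4,4}^+$ and vanishes on $D$. Thus $\lambda=10$.

Suppose that a 4-invariant $W$ induces the $\mathfrak{sl}_2$ weight system. Then $W$ is multiplicative, because $\gamma$ is onto. So $w=\log W$ must respect (8). We show that the coefficients of $c^4$ disagree.

Choose an orthonormal basis $x_1,x_2,x_3$ of $\mathfrak{sl}_2$, normalized so that $c=\sum x_i^2$ acts on spin $l$ by $l(l+1)$. Let $\pi_l$ be the projection of $U(\mathfrak{sl}_2)$ onto its spin-$l$ part under the adjoint action. On that part, the operator $T(Y)=\sum x_iYx_i$ is multiplication by $c-l(l+1)/2$.

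Taking $l=1$ gives $W(G^+)=(c-1)W(G)$ for intersection graphs $G$. As in Lemma 9, it follows that $w(G^+)=-w(G)$.

Let $I$ run over the words of length $a$ in $1,2,3$, and let $\bar I$ be the reversed word. Then $W(K_{a,r})=\sum_IT^r(x_I)\,x_{\bar I}$. In the notation of §4.3,
$$m_a=\sum_l q^{\,l(l+1)/2}\sum_I\pi_l(x_I)\,x_{\bar I},\qquad q=e^{-y}.$$
The inner sum is central, and is a polynomial in $c$ of degree at most $a$. So $\kappa_a$ has degree at most $a$ in $c$, and $w(D)$ has no $c^4$ term.

The coefficient of $c^a$ in the inner sum can be computed in the symmetric algebra, by restricting to the unit sphere. It is the degree-$l$ spherical harmonic component of $v\mapsto(v\cdot v')^a$, evaluated at $v=v'$. This is the coefficient of the Legendre polynomial $P_l(z)$ in $z^a$. Hence the leading coefficients of $m_1,\dots,m_4$ are
$$q,\qquad\frac{1+2q^3}3,\qquad\frac{3q+2q^6}5,\qquad\frac{7+20q^3+8q^{10}}{35}.$$
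The coefficient of $c^4$ in $\kappa_4=m_4-4m_3m_1-3m_2^2+12m_2m_1^2-6m_1^4$ is therefore
$$-\tfrac2{15}+\tfrac85q^2-\tfrac{16}{21}q^3-6q^4+8q^5-\tfrac43q^6-\tfrac85q^7+\tfrac8{35}q^{10}.$$
Its fourth and fifth $y$-derivatives at $0$ are $144$ and $-4320$. So the coefficient of $c^4$ in $w$ is $-4320$ on the left of (8) and $-1440$ on the right, a contradiction. ∎

## 7. Proof of Theorem 4

In this section graphs have vertices of degree 1 or 3, and may have loops and multiple edges. A loop counts as a cycle.

Let $\mathcal J_n$ be the space of connected vertex-oriented graphs with $2n$ vertices, modulo AS and IHX. By [BN], $\mathcal A$ is the symmetric algebra on the part of $\bigoplus\mathcal J_n$ spanned by graphs with a univalent vertex. We first bound $\dim\mathcal J_n$.

Let $e$ be an edge joining distinct trivalent vertices $u,v$. The four other half-edges at $u$ and $v$ can be split into two pairs in three ways. A **flip** at $e$ replaces the present splitting by one of the other two. The IHX relation says that a graph and its two flips add up to zero, with suitable signs.

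So the set $\Sigma$ of graphs on which a given linear form on $\mathcal J_n$ is nonzero has the following property:

$(\dagger)$ *If $\Gamma\in\Sigma$, then at every such edge at least one of the two flips of $\Gamma$ lies in $\Sigma$.*

We use the familiar fact that the legs of a cycle commute modulo graphs in which that cycle is shorter [BN], [Kn], [W]. The new step is to apply it to a largest packing of cycles, so as to cut the graph cheaply, and then to iterate.

### 7.1. Many cycles or small pieces

A **$t$-splitting** of a graph with $2n$ vertices, relative to an integer $k\geq1$, is a partition of its vertex set such that:

- there are at most $2^t$ parts;
- each part has at most $1+(2/3)^t\,2n$ vertices;
- at most $2kt+2^t-1$ edges join different parts.

**Proposition 11.** *Let $\Sigma$ be a nonempty set of isomorphism classes of graphs with $2n$ vertices that satisfies $(\dagger)$. Suppose no graph in $\Sigma$ has $k$ vertex-disjoint cycles. Then for every $t\ge0$, some graph in $\Sigma$ has a $t$-splitting.*

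*Proof.* The case $t=0$ is trivial. Assume the claim for $t$.

Consider all triples consisting of a graph $\Gamma\in\Sigma$, a $t$-splitting of $\Gamma$, and a family $\mathcal C$ of vertex-disjoint cycles, each lying inside a part. Choose a triple with $|\mathcal C|$ as large as possible. Subject to that, make the total length of $\mathcal C$ as small as possible. Call such triples *optimal*. By hypothesis $|\mathcal C|<k$.

*Step 1: deleting the edges of $\mathcal C$ turns each part into a forest.* After the deletion, every vertex of a cycle of $\mathcal C$ has degree at most one. A remaining cycle inside a part would thus be disjoint from $\mathcal C$, contrary to maximality.

*Step 2: the vertices of each cycle can be reordered arbitrarily.* Let $uv$ be an edge of $C\in\mathcal C$ with $u\ne v$. Let $c_u,c_v$ be the other half-edges of $C$ at $u$ and $v$, and let $l_u,l_v$ be the remaining half-edges at these vertices. Since $u$ and $v$ lie in the same part, the partition is still a $t$-splitting after either flip at $uv$.

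The flip to $\{c_u,c_v\},\{l_u,l_v\}$ shortens $C$ by one and leaves the other cycles unchanged. By optimality, its result is not in $\Sigma$. By $(\dagger)$, the result of the flip to $\{c_u,l_v\},\{c_v,l_u\}$ is in $\Sigma$.

Name the two vertices so that $u$ keeps $l_u$ and $v$ keeps $l_v$. Then this second flip transposes $u$ and $v$ along $C$, and it fixes every edge not on $C$. The new triple is again optimal, so we may repeat. Adjacent transpositions generate all orders.

*Step 3: cut each part in two.* A forest of maximum degree at most 3 on $m\ge2$ vertices can be divided into two sets of size at most $(2m+1)/3$, joined by at most one edge. To see this, add edges to obtain a tree of maximum degree at most 3. Take a vertex all of whose branches have at most $m/2$ vertices, and cut off its largest branch. That branch has at least $(m-1)/3$ vertices.

Divide each forest from Step 1 in this way into red and blue vertices, leaving one-vertex parts alone. By Step 2, reorder each cycle so that its red vertices are consecutive. This does not change the forests, and now each cycle has at most two red–blue edges.

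We have created at most $2k+2^t$ new edges between different parts. Moreover $(2m+1)/3=1+\frac23(m-1)$. So the refined partition is a $(t+1)$-splitting of a graph in $\Sigma$. ∎

It follows that no nonzero linear form on $\mathcal J_n$ vanishes on all graphs of the following two types:

- **(a)** connected graphs with $k$ vertex-disjoint cycles;
- **(b)** connected graphs with a $t$-splitting.

Hence these graphs span $\mathcal J_n$.

### 7.2. Counting

For large $n$, take
$$t=\lfloor\sqrt{\log n}\rfloor,\qquad k=\lceil0.22\,n/\sqrt{\log n}\rceil.$$

A connected graph with $2n$ vertices has at most $n+1$ edges outside a spanning tree. Cut each of them in the middle. The result is a tree with at most $4n+2$ vertices, of which at most $2n+2$ are cut ends. There are $e^{O(n)}$ such trees, even when the cut ends are distinguished and a subset of the edges is marked. The graph is recovered by pairing the cut ends.

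*Type (a).* Choose a spanning tree containing all but one edge of each of the $k$ cycles. Mark the edges of these cycles. After cutting, they form $k$ disjoint paths, and the two ends of each path must be paired. The other ends can be paired in at most $(2n+2)^{n+1-k}$ ways. So the number of graphs of type (a) is at most
$$e^{O(n)}\,n^n\exp\big(-0.22\,n\sqrt{\log n}\big).$$

*Type (b).* Choose a spanning tree containing a maximal forest of each part. Mark the edges joining different parts. Their number is at most
$$x=2kt+2^t=(0.44+o(1))\,n.$$
The two ends of an unmarked cut edge lie in the same component of the unmarked subforest. Such a component has at most $M=7(2/3)^tn$ cut ends, and $1\le M\le2n+2$. So there are at most $(2n+2)^xM^{\,n+1-x}$ pairings. The number of graphs of type (b) is therefore at most
$$e^{O(n)}\,n^n\exp\Big(-\big(0.56\log\tfrac32-o(1)\big)\,n\sqrt{\log n}\Big).$$

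We have $0.56\log\frac32>0.227$. So there is a constant $C$ such that, for all $n\ge1$,
$$\dim\mathcal J_n\le(C\rho(n))^n,\qquad\rho(n)=n\,e^{-0.22\sqrt{\log n}}.$$
The function $\rho$ is increasing on the positive integers. Summing over the $2^{n-1}$ compositions of $n$ gives
$$\dim\mathcal A_n\le\sum_{n_1+\dots+n_j=n}\ \prod_i\dim\mathcal J_{n_i}\le(2C\rho(n))^n.$$
Since $n^n\le e^nn!$ and $0.22>\frac15$, both assertions of Theorem 4 follow. ∎

**Remark.** The signs in the IHX relation played no role. So the bound holds for the top-degree (trivalent) homology of both the odd and the even Kontsevich graph complex, in loop order $g=n+1$. For large even $g$, the total homology has dimension at least $(\varepsilon g)^g$ for some $\varepsilon>0$ [Bo]. The trivalent part is thus a superexponentially small fraction of it.
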